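\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Observability for Coulomb systems]
{Observability for many-body Schr\"odinger equations with Coulomb interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Schr\"odinger equation for any number of particles with
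Coulomb interactions, on a flat torus or in a box, is observable from every
space-time set of positive measure. The same is true for atoms, molecules and
crystals in the whole space, if the set is periodic in space. We also allow
potentials in $L^q$, with an exponent which does not depend on the number of
particles. The proof uses smoothing estimates in mixed coordinates and an
induction which averages the potential in one direction at a time.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the observation and control of $N$ quantum particles which
interact through singular forces. We begin by describing the problem.

The particles move in a space $X$, which is a flat torus $\R^d/\Gamma_0$, a box
$\prod_{k=1}^d(0,\ell_k)$ with Dirichlet or with Neumann boundary conditions,
or $\R^d$. The Hamiltonian on $L^2(X^N)$ is
\begin{equation}\label{ham}
H=-\sum_{i=1}^N\kappa_i\Delta_{x_i}+\sum_{i=1}^N V_i(x_i)
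+\sum_{i<j}V_{ij}(x_i-x_j),\qquad \kappa_i>0 .
\end{equation}
The evolution is \emph{observable} from $\Omega\subset(0,T)\times X^N$ if
\begin{equation}\label{obs}
\|u\|_{L^2(X^N)}^2\le C\int_\Omega |e^{-itH}u|^2\,dx\,dt
\qquad\text{for all }u\in L^2(X^N).
\end{equation}
We are interested in arbitrarily small sets $\Omega$, which many classical
trajectories never meet.

On a torus $\T^n$ with no potential, \eqref{obs} holds for all nonempty open
sets, by work of Haraux \cite{Har}, Jaffard \cite{Jaf} and Komornik \cite{Kom}.
Burq and Zworski \cite{BZw} allowed smooth potentials for $n=2$, and
Anantharaman and Maci\`a \cite{AM} allowed Riemann integrable potentials for
all $n$. Rougher potentials were treated by Bourgain, Burq and Zworski
\cite{BBZ} ($L^2$, $n=2$) and by Bourgain \cite{Bou} ($L^\infty$, $n=3$). See
\cite{LY} for quantitative estimates, and \cite{WZZ} for singular potentials on
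hyperbolic surfaces. In $\R^n$, the free equation is observable from periodic
open sets \cite{Wun,Tau}; see also \cite{GK}. For $n=2$, Le Balc'h and Martin
\cite{LM} allowed periodic measurable sets and bounded potentials with the same
periods.

The closest work is that of Burq and Zhu \cite{BZhu}. They reduced
observability from space-time sets of positive measure, for bounded potentials
on the standard torus, to uniform integrability of free waves. That property
follows from the lossless Strichartz estimates obtained recently; see
\cite{Dec}, and the references in \cite{Wei} for the standard torus. We shall
use these estimates in the following form.

\begin{theorem}[{\cite[Corollary 1.5]{Dec}}]\label{str}
If $\T$ is a flat torus of dimension $m\ge1$ and $2\le p<\min\{4,2+4/m\}$, then
$\|e^{it\Delta}f\|_{L^p([0,1]\times\T)}\le C\|f\|_{L^2(\T)}$.
\end{theorem}

The observability results just listed do not apply to interacting electrons.
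The configuration space has dimension $n=3N$, while the potential is locally in
$L^q$ only for $q<3$. The criterion stated in the introduction of \cite{BZhu}
asks, among other things, for $q\ge n/2$, and this fails as soon as $N\ge2$. To
our knowledge, observability from arbitrary open sets has been open for every
such $N$.

We assume that each $V_i$ and $V_{ij}$ is a finite sum of real functions $f$ on
$\R^d$, where each $f$ is invariant under some discrete subgroup
$Z\subset\R^d$ and satisfies one of the following conditions.
\begin{itemize}
\item[(V1)] $f\in L^q(\R^d/Z)$ with $q_*(d)<q<\infty$, where
$q_*(d)=\max\{2,\frac{d+2}2,\frac{2d}3\}$.
\item[(V2)] $d=3$, and $f$ is continuous on $\R^3/Z$ away from a point $a$,
tends to zero at infinity if $\R^3/Z$ is not compact, and is $O(|x-a|^{-s})$
near $a$ for some $0<s<\frac32$.
\end{itemize}
On the torus we take $Z=\Gamma_0$. Otherwise $Z$ may have any rank, including
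zero, and may change from one summand to another. The Coulomb potential and its
periodic version satisfy (V2). Thus \eqref{ham} includes the electron gas,
molecules with fixed or moving nuclei, and $N$ electrons in an infinite
crystal. There is no condition on the signs or the sizes of the potentials.

Our main result is the following.

\begin{theorem}\label{main}
Let $d,N\ge1$, $T>0$, and let $H$ be as above. Let
$\Omega\subset(0,T)\times X^N$ be a measurable set of positive measure. If
$X=\R^d$, assume that $\Omega$ is invariant under some lattice of full rank in
$\R^{dN}$. Then \eqref{obs} holds.
\end{theorem}

The lattice need not be related to the periods of the potentials. Bosons and
fermions are covered by restricting to an invariant subspace.

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{main}, the following hold.
\begin{itemize}
\item[(a)] For any $u_0,u_1\in L^2(X^N)$ there is $F\in L^2(\Omega)$ such that
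the solution of $i\partial_tu=Hu+\one_\Omega F$, $u(0)=u_0$, satisfies
$u(T)=u_1$.
\item[(b)] Let $X$ be a torus or a box. If $\omega\subset X^N$ has positive
measure, then $\int_\omega|\psi|^2\ge c(\omega)>0$ for all normalized
eigenfunctions $\psi$ of $H$. Every weak-$*$ limit of the measures
$|\psi|^2dx$ is equivalent to Lebesgue measure.
\end{itemize}
\end{corollary}

For the Laplacian, the absolute continuity in (b) is a theorem of Bourgain; see
\cite{Jak}.

\begin{remark}\label{indep}
Theorem \ref{str} comes from a recent preprint, so we keep track of its use.
When all summands satisfy (V2) and $\Omega$ is open, our proof of Theorem
\ref{main} does not use it. This includes all the Coulomb systems above. In
every case the proof is by contradiction and gives no explicit constant. We do
not claim that the exponents in (V1) and (V2) are optimal.
\end{remark}

Here is an outline of the argument. We need a lower bound for the operator
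\[
\G=\int_0^Te^{itH}\,\one_\Omega(t,\cdot)\,e^{-itH}\,dt .
\]
Each pair potential is estimated in its own relative coordinate, with an $L^2$
norm in all the other variables. This technique is used in Euclidean space in
\cite{IO,Hong,CGMZ}. It shows that $\G$ is a norm limit of operators of the
same form with smooth coefficients. That is not yet a lower bound, since the
observability constants of the approximations might degenerate. It does,
however, allow us to localize $\G$ in frequency.

On a ball of fixed radius around a large frequency with direction $e$, the
coefficients can be replaced by their averages along $e$, as in \cite{AM,BZw}.
The averaged problem has one dimension less. The lower bound supplied by
induction depends on $e$, and the radius needed for the localization depends on
that lower bound. To avoid circularity we adapt the nested localization of
Lindner and Seidel \cite{LS}, from the theory of limit operators. It selects
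one direction which serves for all radii at once. Bounded energies are then
handled by Garrigue's unique continuation theorem \cite{Gar}. We work in the
whole space throughout, and deduce the results for tori and boxes at the end.

\section{Smoothing estimates}

We write $\|\cdot\|$ for the $L^2$ norm and for the operator norm, and
$\la a\ra=(1+a^2)^{1/2}$. Lattices always have full rank.

\subsection{Set-up}
Let $E$ be a Euclidean space of dimension $n$. Put $D=-i\nabla$,
$H_0=-\Delta$, $H_V=H_0+V$ and $\tau_yf=f(\cdot+y)$. We need a class of
potentials on $E$ which is stable under averaging.

Let $G\subset E$ be a closed subgroup. Its identity component $G^0$ is a
subspace, and $G=Z+G^0$, where $Z$ is a discrete subgroup of $F=(G^0)^\perp$.
We use the mixed coordinates $x=(y,z)\in F\times G^0$ and write $m(G)=\dim F$.
Functions on $E/G=F/Z$ are regarded as $G$-invariant functions on $E$. The case
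$G=E$ gives the constants.

A \emph{weight} is a finite sum
\[
w=\sum_aW_a,\qquad 0\le W_a\in L^{q_a}(E/G_a),\qquad
\max\{2,\tfrac23m(G_a)\}<q_a<\infty .
\]
For each term, apply the H\"older and Sobolev inequalities on unit cubes of
$F$, with $z$ fixed. This gives
\begin{equation}\label{sob}
\|wu\|\le C\|u\|_{H^\sigma},\qquad \sigma=\max_a\frac{m(G_a)}{q_a}<\frac32 .
\end{equation}
Hence, if $V$ is real and $|V|\le w$, then $H_V$ is self-adjoint on $H^2(E)$
and bounded below. A weight is \emph{smoothing} if, for some $0<\gamma<1$,
\begin{equation}\label{S}
\int w|u|^2\le C\|\la H_0-\lambda\ra^{\gamma/2}u\|^2
\qquad\text{for all }\lambda\in\R,\ u\in H^2(E).
\end{equation}
Nonnegative constants, and sums of smoothing weights, are smoothing.

Let $\B(E)$ be the space of real functions
$U(x)=\int e^{ix\cdot\eta}\,d\mu_U(\eta)$, where $\mu_U$ is a finite complex
measure with compact support. A real function $V$ is \emph{admissible} if there
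is a smoothing weight $w$ such that, for every $0<\eps\le1$,
\begin{equation}\label{adm}
|V-U|\le\eps w\quad\text{a.e., for some }U\in\B(E).
\end{equation}
Admissible potentials form a vector space. After enlarging $w$ once, we may and
shall assume that $|V|\le w$ and $|U|\le w$ in \eqref{adm}.

Fix $T>0$. For a bounded real measurable function $f(t,x)$, define
\[
\G(V,f)=\int_0^Te^{itH_V}f(t,\cdot)\,e^{-itH_V}\,dt .
\]
An \emph{observation function} is a measurable $\chi:\R\times E\to[0,1]$ which
vanishes for $t\notin[0,T]$, is periodic in $x$ under a lattice $\Gamma$, and
is not zero almost everywhere.

\subsection{Statement of the estimates}

\begin{proposition}\label{smooth}
The following functions $W$ are smoothing weights.
\begin{itemize}
\item[(a)] Any $0\le W\in L^q(E/G)$ with $q_*(m(G))<q<\infty$.
\item[(b)] $W=\delta^{-s}\one_{\{\delta<1\}}$, where $\delta(x)=\dist(x,a+G)$,
$m(G)=3$ and $0<s<\frac32$.
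\end{itemize}
\end{proposition}

\begin{proposition}\label{cont}
\begin{itemize}
\item[(a)] Let $w$ be a smoothing weight. If $V,V'$ are real, $|V|,|V'|\le w$
and $|V-V'|\le\eps w$, then
\[
\sup_{0\le t\le T}\|e^{-itH_V}-e^{-itH_{V'}}\|\le C(w,T)\,\eps .
\]
\item[(b)] Let $V$ be admissible. If $f_k$ are real, uniformly bounded and
$\Gamma$-periodic, and $f_k\to0$ in $L^1([0,T]\times E/\Gamma)$, then
$\|\G(V,f_k)\|\to0$.
\end{itemize}
\end{proposition}

Call a function \emph{simple} if it is a finite sum
$\sum_l\one_{I_l}(t)f_l(x)$, where the $I_l\subset[0,T]$ are intervals and the
$f_l$ are real $\Gamma$-periodic trigonometric polynomials. By Fej\'er's
theorem, an observation function $\chi$ is an $L^1$ limit of uniformly bounded
simple functions. Proposition \ref{cont} therefore allows us to approximate
$\G(V,\chi)$ in norm by $\G(U,f)$, with $U\in\B(E)$ and $f$ simple.

Theorem \ref{str} enters only in Propositions \ref{smooth}(a) and
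\ref{cont}(b). If $\chi$ is continuous, every approximation of $\chi$ made in
this paper is uniform. The trivial bound $\|\G(V,f)\|\le T\|f\|_\infty$ then
replaces Proposition \ref{cont}(b).

\subsection{Reduction to mixed coordinates}\label{red}
Let $W$ be as in Proposition \ref{smooth}, with $m=m(G)\ge1$. Complete $Z$ to a
lattice $\Gamma_1=Z\oplus Z'$ of $F$. It suffices to prove \eqref{S} for a
$\Gamma_1$-periodic majorant of $W$, which we again call $W$. In case (a) we
take $(\sum_{g\in Z'}\tau_gW^q)^{1/q}\in L^q(F/\Gamma_1)$. In case (b), after a
translation, we take $\dist(y,\Gamma_1)^{-s}$.

Let $\Gamma_1^*$ be the dual lattice. For $\theta\in F$, $\nu\in\R$ and
$M\ge1$, put
\[
S=\{k\in\Gamma_1^*:\ \big||k+\theta|^2-\nu\big|\le M\}.
\]

\begin{lemma}\label{window}
Suppose that for some $0<\beta<1$, uniformly in $\theta$, $\nu$ and $M$,
\begin{equation}\label{W}
\int_{F/\Gamma_1}W|v|^2\le CM^\beta\|v\|^2
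\qquad\text{whenever }v(y)=\sum_{k\in S}a_ke^{ik\cdot y}.
\end{equation}
Then $W$ satisfies \eqref{S} for every $\gamma\in(\beta,1)$.
\end{lemma}

\begin{proof}
Suppose first that $\hat u$ is supported in $\{||\xi|^2-\lambda|\le M\}$. Put
\[
v_{\theta,\zeta}(y)=\sum_{k\in\Gamma_1^*}\hat u(k+\theta,\zeta)e^{ik\cdot y}.
\]
Plancherel's theorem in $z$ and the Floquet decomposition in $y$ give
\[
\int_EW|u|^2=c\int_{G^0}\int_{F/\Gamma_1^*}\int_{F/\Gamma_1}
W|v_{\theta,\zeta}|^2\,dy\,d\theta\,d\zeta,
\]
and the same identity holds with $W$ replaced by $1$. By \eqref{W} with
$\nu=\lambda-|\zeta|^2$, we get $\int W|u|^2\le CM^\beta\|u\|^2$.

For general $u\in H^2$, let $u_M$ be the part of $u$ on which
$M/2\le\la H_0-\lambda\ra<M$, for $M=2,4,8,\dots$. Then
\[
\|W^{1/2}u\|\le C\sum_MM^{\beta/2}\|u_M\|
\le C\|\la H_0-\lambda\ra^{\gamma/2}u\| . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}(a)]
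Put $p=2q/(q-1)$, so that $2<p<\min\{4,2+4/m\}$. For $v$ as in \eqref{W}, let
\[
v(t,y)=\sum_{k\in S}a_ke^{ik\cdot y-it(|k+\theta|^2-\nu)} .
\]
Then $|v(t,y)|=|e^{it\Delta}v|(y-2t\theta)$. By Theorem \ref{str},
$\|v(t,y)\|_{L^p(I\times F/\Gamma_1)}\le C\|v\|$ for every unit interval $I$.
Take a Schwartz function $\phi$ with $\hat\phi=1$ on $[-1,1]$. Then
$v(y)=\int M\phi(Mt)v(t,y)\,dt$, and so
\[
\|v\|_{L^p}\le C\sum_{l\in\Z}\|M\phi(M\cdot)\|_{L^{p'}([l,l+1])}\|v\|
\le CM^{1/p}\|v\| .
\]
H\"older's inequality gives \eqref{W} with $\beta=2/p$.
\end{proof}

Part (b) is proved in Section \ref{coulomb}.

\subsection{Proof of Proposition \ref{cont}}
Part (a) is a standard smoothing argument in the sense of Kato \cite{Kato}. For
$K\ge1$ let $P=|H_0-\lambda-iK|$. Since
$\la H_0-\lambda\ra^\gamma\le K^{\gamma-1}P$, we can fix $K$ so that
$\|w^{1/2}P^{-1/2}\|^2\le\frac12$ for all $\lambda$. If $u\in H^2$ and
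$g=(H_V-\lambda-iK)u$, then
\[
\|P^{1/2}u\|=\|P^{-1/2}(g-Vu)\|\le\|g\|+\tfrac12\|P^{1/2}u\| .
\]
Consequently
\[
\|w^{1/2}u\|\le2\|(H_V-\lambda-iK)u\|\qquad\text{for all }\lambda\in\R .
\]
Apply this to $\int e^{it\lambda}\phi(t)e^{-itH_V}u\,dt$, where
$\phi\in C_c^\infty(\R)$ equals $1$ on $[-T,T]$. Integration by parts in $t$
and Plancherel's theorem in $\lambda$ yield
\[
\int_{-T}^T\|w^{1/2}e^{-itH_V}u\|^2dt\le C(w,T)\|u\|^2 .
\]
The same holds for $V'$. For $u,v\in H^2$, Duhamel's formula now gives
\begin{align*}
|\la v,(e^{-itH_V}-e^{-itH_{V'}})u\ra|
&\le\eps\int_0^t\|w^{1/2}e^{i(t-s)H_V}v\|\,\|w^{1/2}e^{-isH_{V'}}u\|\,ds\\
&\le C\eps\|u\|\|v\| .
\end{align*}

For (b), part (a) allows us to assume that $V$ is bounded. We have
\[
|\la u,\G(V,f)u\ra|\le\big\||f|^{1/2}e^{-itH_V}u\big\|_{L^2([0,T]\times E)}^2 .
\]
Write $e^{-itH_V}u=e^{-itH_0}u+\int_0^te^{-itH_0}g(s)\,ds$, where
$\|g(s)\|\le\|V\|_\infty\|u\|$. By Minkowski's inequality, it suffices to bound
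the right-hand side above when $V=0$. Use the Floquet decomposition for
$\Gamma$. On each fiber the modulus of a free wave is that of a periodic free
wave translated by $2t\theta$. Theorem \ref{str}, with any allowed $p>2$, and
H\"older's inequality give the bound
$C\|f\|_{L^{p/(p-2)}([0,T]\times E/\Gamma)}\|u\|^2$. For $f=f_k$, this norm
tends to zero. \qed

\section{Proof of Theorem \ref{main}}

We shall deduce Theorem \ref{main} from the following statement.

\begin{theorem}\label{general}
Let $V$ be an admissible potential on $E$ and let $\chi$ be an observation
function. Then $\G(V,\chi)\ge c$ for some $c>0$.
\end{theorem}

The proof is by induction on $n=\dim E$. If $n=0$, then
$\G(V,\chi)=\int\chi\,dt>0$. From now on $n\ge1$, and we assume the theorem in
dimension $n-1$. Adding a constant to $V$ does not change $\G(V,\chi)$, so we
also assume $H_V\ge1$.

\subsection{Averaging in one direction}\label{avsec}
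Let $e$ be a unit vector, let $L=e^\perp$, and put
$A_rf=r^{-1}\int_0^r\tau_{se}f\,ds$. We write $f_e$ for the limit of $A_rf$ in
$L^2_{loc}$ as $r\to\infty$. In all the cases below $f_e$ is constant along
$e$, so it is also a function on $L$.

\begin{lemma}\label{stable}
The averages $V_e$ and $\chi_e$ exist. Both on $E$ and on $L$, the function
$V_e$ is admissible and $\chi_e$ is an observation function. More precisely,
\eqref{adm} implies $|V_e-U_e|\le\eps w_e$, where $U_e\in\B$ and $w_e$ is a
smoothing weight. If $\chi$ is continuous, so is $\chi_e$.
\end{lemma}

\begin{proof}
If $U\in\B(E)$, then $A_rU$ converges uniformly, and $\mu_{U_e}$ is the
restriction of $\mu_U$ to $L$.

Let $W\in L^q(E/G)$ be a term of $w$. By the mean ergodic theorem, $A_rW$
converges in $L^q(E/G)$. The limit $W_e$ is invariant under
$G'=\overline{G+\R e}$. Therefore $W_e\in L^q(E/G')$; it is zero if $G'/G$ is
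not compact. Since $E/G'=L/(G'\cap L)$ and $m(G')\le m(G)$, the function $w_e$
is a weight on $E$ and on $L$.

Inequality \eqref{S} holds with the same constant for all translates of $w$. So
it holds for $A_rw$ and, by Fatou's lemma, for $w_e$ on $E$. Test it on
$v(x')\,\delta^{1/2}\phi(\delta s)$, where $x=x'+se$ with $x'\in L$ and
$\phi\in C_c^\infty(\R)$, and let $\delta\to0$. This gives \eqref{S} for $w_e$
on $L$. Since $|A_rV-A_rU|\le\eps A_rw$ and $\eps$ is arbitrary, $A_rV$
converges in $L^2_{loc}$, and $|V_e-U_e|\le\eps w_e$.

Finally, $\chi_e(t,\cdot)$ is the average of $\chi(t,\cdot)$ over translations
by the closure of $\R e$ in $E/\Gamma$. This operation preserves the bounds,
the integral and continuity. On $L$, the function $\chi_e$ is invariant under
the cocompact closed subgroup $\overline{\Gamma+\R e}\cap L$, which contains a
lattice of $L$.
\end{proof}

On $L^2(E)=L^2(L)\otimes L^2(\R e)$, the free motion along $e$ commutes with
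$V_e$ and $\chi_e$. Thus $\G(V_e,\chi_e)$ is the tensor product of the
corresponding operator on $L^2(L)$ with the identity. The induction hypothesis
gives
\begin{equation}\label{ind}
\G(V_e,\chi_e)\ge c_e>0\qquad\text{on }L^2(E).
\end{equation}
No uniformity in $e$ is asserted.

\begin{proposition}\label{average}
Let $|\xi_j|\to\infty$ and $\xi_j/|\xi_j|\to e$. Put
$\Pi_j^r=\one_{\{|D-\xi_j|\le r\}}$. Then, for every fixed $r$,
\[
\big\|\Pi_j^r\big(\G(V,\chi)-\G(V_e,\chi_e)\big)\Pi_j^r\big\|\to0 .
\]
\end{proposition}

\begin{proof}
Averaging of periodic functions is a contraction in $L^1$ and in $L^\infty$. By
Lemma \ref{stable} and Proposition \ref{cont}, we may therefore replace $V$ by
$U\in\B(E)$ and $\chi$ by a simple function $\sum_l\one_{I_l}f_l$.

We claim that if $U_1,U_2,f\in\B(E)$ and $f_e=0$, then for every $r$
\begin{equation}\label{osc}
\sup_{I}\Big\|\int_Ie^{itH_{U_1}}f\,e^{-itH_{U_2}}dt\ \Pi_j^r\Big\|\to0,
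\end{equation}
where $I$ runs over the subintervals of $[0,T]$.

Suppose first that $U_1=U_2=0$. We have
\[
\int_Ie^{itH_0}e^{ix\cdot\eta}e^{-itH_0}dt
=e^{ix\cdot\eta}\int_Ie^{it(2\eta\cdot D+|\eta|^2)}dt .
\]
On the range of $\Pi_j^r$, the norm of this operator is at most
\[
\min\Big\{T,\ \frac{2}{(2|\eta\cdot\xi_j|-2r|\eta|-|\eta|^2)_+}\Big\},
\]
which tends to zero for $\eta\notin L$. Since $|\mu_f|(L)=0$, \eqref{osc}
follows by dominated convergence.

In general, put $Q_i(t)=e^{itH_0}e^{-itH_{U_i}}$. The integrand in \eqref{osc}
is $Q_1(t)^*e^{itH_0}fe^{-itH_0}Q_2(t)$, and the $Q_i$ are Lipschitz in norm.
Divide $I$ into $J$ equal intervals and freeze $Q_1$ and $Q_2$ on each of them.
The total error is $O(1/J)$, uniformly in $j$ and $I$. The Dyson series for
$Q_2(t)$ converges in norm, uniformly on $[0,T]$. Its terms of order at most
$k$ map the range of $\Pi_j^r$ into the range of $\Pi_j^{r+k\rho}$, if
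$\supp\mu_{U_2}\subset\{|\eta|\le\rho\}$. So the free case applies to the
truncated series. Letting $j$, then $k$, then $J$ tend to infinity proves
\eqref{osc}.

Take $(U_1,U_2,f)=(U,U_e,U-U_e)$. By Duhamel's formula,
\[
\sup_{0\le t\le T}\|(e^{-itH_U}-e^{-itH_{U_e}})\Pi_j^r\|\to0 .
\]
Between the projections, we may thus replace $U$ by $U_e$. Taking
$(U_1,U_2,f)=(U_e,U_e,f_l-(f_l)_e)$, we may then replace each $f_l$ by its
average.
\end{proof}

\subsection{The high frequency estimate}
Write $\G=\G(V,\chi)$. We first show that it can be localized in frequency.

\begin{lemma}\label{loc}
For every $\eps>0$ there is $r>0$ with the following property. For every unit
vector $u$ there is a unit vector $v$ such that
\[
\supp\hat v\subset\supp\hat u,\qquad \operatorname{diam}\supp\hat v\le r,
\qquad\la v,\G v\ra\le\la u,\G u\ra+\eps .
\]
\end{lemma}

\begin{proof}
We have $\tau_y\G(U,f)\tau_{-y}=\G(\tau_yU,\tau_yf)$. If $U\in\B(E)$ and $f$ is
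simple, this is norm continuous in $y$, by Duhamel's formula. Since $\G$ is a
norm limit of such operators,
\begin{equation}\label{trans}
\|\tau_{-y}\G\tau_y-\G\|\to0\qquad\text{as }y\to0 .
\end{equation}

Fix $\rho_1\in C_c^\infty(\{|\xi|<\frac12\})$ with $\|\rho_1\|=1$, and write
\[
\rho_r(\xi)=r^{-n/2}\rho_1(\xi/r)=\int\check\rho_r(y)e^{iy\cdot\xi}dy .
\]
Put
$u_\zeta=\rho_r(D-\zeta)u=\int\check\rho_r(y)e^{-iy\cdot\zeta}\tau_yu\,dy$.
Then $\int\|u_\zeta\|^2d\zeta=1$, and Plancherel's theorem in $\zeta$ gives
\[
\int\la u_\zeta,\G u_\zeta\ra\,d\zeta
=(2\pi)^n\int|\check\rho_r(y)|^2\la\tau_yu,\G\tau_yu\ra\,dy .
\]
The probability density $(2\pi)^n|\check\rho_r|^2$ concentrates at the origin
as $r\to\infty$. By \eqref{trans}, the right-hand side is at most
$\la u,\G u\ra+\eps$ for some $r$ independent of $u$. Hence
$v=u_\zeta/\|u_\zeta\|$ has the required properties for some $\zeta$ with
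$u_\zeta\ne0$.
\end{proof}

\begin{proposition}\label{high}
There is $C_0$ such that, for all $u\in L^2(E)$,
\begin{equation}\label{weak}
\|u\|^2\le C_0\la u,\G u\ra+C_0\|H_V^{-1}u\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Since $H_V\one_{\{|D|<R\}}$ is bounded, we have
$\|\one_{\{|D|<R\}}u\|\le C_R\|H_V^{-1}u\|$. By the triangle inequality for
$\|\G^{1/2}u\|$, it suffices to find $R$ and $c>0$ such that
$\la u,\G u\ra\ge c\|u\|^2$ whenever $\supp\hat u\subset\{|\xi|\ge R\}$.

Suppose that this is impossible. Then there are unit vectors $u_j$ with
$\supp\hat u_j\subset\{|\xi|\ge j\}$ and $\la u_j,\G u_j\ra\le2^{-j}$. Let
$r_i$ be given by Lemma \ref{loc} for $\eps=2^{-i}$. Following \cite{LS}, we
start from $u_j$ and apply the lemma repeatedly, in the order
$i=j,j-1,\dots,1$. We obtain unit vectors $u_{j,i}$ with
\[
\supp\hat u_{j,1}\subset\dots\subset\supp\hat u_{j,j}\subset\{|\xi|\ge j\},
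\qquad\operatorname{diam}\supp\hat u_{j,i}\le r_i,
\]
and
\[
\la u_{j,i},\G u_{j,i}\ra\le2^{-j}+\sum_{l=i}^j2^{-l}=2^{1-i}.
\]
Choose $\xi_j\in\supp\hat u_{j,1}$. Then $\Pi_j^{r_i}u_{j,i}=u_{j,i}$ for
\emph{every} $i\le j$. Along a subsequence, $\xi_j/|\xi_j|$ converges to a unit
vector $e$, which does not depend on $i$. Fix $i$ and let $j\to\infty$ along
this subsequence. Proposition \ref{average} and \eqref{ind} give
$c_e\le2^{1-i}$. Since $i$ is arbitrary, this is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{general}}
We need an estimate at bounded energies, whose proof is given in Section
\ref{lowsec}.

\begin{proposition}\label{low}
For every $\Lambda\ge1$ there is $c>0$ such that $\la u,\G u\ra\ge c\|u\|^2$
for all $u$ in the range of $\one_{[1,\Lambda]}(H_V)$.
\end{proposition}

The last term in \eqref{weak} is not compact, so the uniqueness-compactness
argument of \cite{BLR} does not apply directly. We carry out a version of it
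for spectral measures.

Suppose that $\|u_j\|=1$ and $\eps_j:=\la u_j,\G u_j\ra\to0$. Let $\mu_j$ be
the spectral measure of $u_j$ for $H_V$. For $k\ge1$ and $h>0$, put
\[
\chi_{k,h}(t,x)=\min_{0\le l\le k}\chi(t+lh,x).
\]
As $h\to0$, this converges to $\chi$ in $L^1$, and uniformly if $\chi$ is
continuous. So there is $h_k>0$ such that
$\|\G(V,\chi_{k,h})-\G\|\le(2C_0)^{-1}$ for $h\le h_k$. For these $h$, and with
$\Lambda^2=2C_0$, \eqref{weak} implies
\[
\|u\|^2\le\Lambda^2\la u,\G(V,\chi_{k,h})u\ra+\Lambda^2\|H_V^{-1}u\|^2 .
\]
Note that $\Lambda$ does not depend on $k$.

Apply this to $u=(e^{-ihH_V}-1)^ku_j$. This vector is a linear combination of
the vectors $e^{-ilhH_V}u_j$, $0\le l\le k$. On each of them the quadratic form
of $\G(V,\chi_{k,h})$ is at most $\eps_j$, because
$\chi_{k,h}(t,x)\le\chi(t+lh,x)$. Hence, for $0<h\le h_k$,
\begin{equation}\label{mom}
\int|e^{-ih\lambda}-1|^{2k}d\mu_j
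\le4^k\Lambda^2\eps_j+\Lambda^2\int|e^{-ih\lambda}-1|^{2k}\lambda^{-2}d\mu_j .
\end{equation}

Take $k=1$ and average over $0<h<\delta$, where $\delta\le h_1$. The average of
$|e^{-ih\lambda}-1|^2$ is $2-2\sin(\delta\lambda)/(\delta\lambda)$, which is at
least $1$ for $\lambda\ge2/\delta$. Therefore
\[
\limsup_j\mu_j([2/\delta,\infty))\le\Lambda^2\delta^2 .
\]
So the sequence $\mu_j$ is tight, and a subsequence converges weakly to a
probability measure $\mu$ on $[1,\infty)$. In \eqref{mom}, let $j\to\infty$,
divide by $h^{2k}$, and let $h\to0$. Fatou's lemma gives
\[
\int\lambda^{2k}d\mu\le\Lambda^2\int\lambda^{2k-2}d\mu,\qquad k\ge1 .
\]
By induction $\int\lambda^{2k}d\mu\le\Lambda^{2k}$, so $\mu$ is supported in
$[1,\Lambda]$. It follows that $u_j-\one_{[1,2\Lambda]}(H_V)u_j\to0$ along the
subsequence. This contradicts Proposition \ref{low}. \qed

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{cor}}
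Give $E=\R^{dN}$ the metric $\sum_i\kappa_i^{-1}|x_i|^2$, so that the kinetic
energy in \eqref{ham} is $H_0$. Let $V$ be the total potential. For a box, put
$\Gamma_0=\prod_k2\ell_k\Z$, and for $y\in\R^d$ let $y^\flat$ be the point with
coordinates $\dist(y_k,2\ell_k\Z)$. The following routine lemma is proved in
the appendix.

\begin{lemma}\label{examples}
The potentials $V$ and $V^\flat(x)=V(x_1^\flat,\dots,x_N^\flat)$ are
admissible. If all summands satisfy {\rm(V2)}, this uses only part {\rm(b)} of
Proposition \ref{smooth}.
\end{lemma}

If $X=\R^d$, apply Theorem \ref{general} with $\chi=\one_\Omega$. When $\Omega$
is open, we can instead take a continuous observation function
$\chi\le\one_\Omega$. The same choice is available in the two cases below, and
this justifies Remark \ref{indep}.

If $X$ is a torus, lift $V$ and $\Omega$ to $E$ and put $\Gamma=\Gamma_0^N$.
Then $H_V$ is the direct integral of the operators
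$H(\theta)=(D+\theta)^2+V$, with common domain $H^2(E/\Gamma)$. Likewise $\G$
is the direct integral of the corresponding operators $\G_\theta$. Hence
$c\le\G_\theta\le\|\G\|$ for almost every $\theta$. As $\theta\to0$, we have
$H(\theta)u\to H(0)u$ for $u\in H^2(E/\Gamma)$. The unitary groups therefore
converge strongly, and so does $\G_\theta$. Thus
\begin{equation}\label{fiber}
c\le\G_0\le\|\G\|,
\end{equation}
and the first inequality gives \eqref{obs}.

If $X$ is a box, extend $u$ to be odd (Dirichlet) or even (Neumann) in each of
the $dN$ coordinates, and periodic. This identifies $H$ with the restriction of
$H_0+V^\flat$ on $E/\Gamma_0^N$ to an invariant subspace. The argument for the
torus applies. Theorem \ref{main} is proved.

For Corollary \ref{cor}(a), let $\G_X$ be the operator $\G$ of the introduction
on $L^2(X^N)$. The control $F=e^{-itH}g$ produces
$u(T)=e^{-iTH}(u_0-i\G_Xg)$, and $\G_X$ is invertible.

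For (b), take $\Omega=(0,T)\times\omega$ to obtain the lower bound. The second
inequality in \eqref{fiber} and Proposition \ref{cont}(b) show that
$\sup_\psi\int_\omega|\psi|^2\to0$ as $|\omega|\to0$. By the Dunford--Pettis
theorem, every weak-$*$ limit of the measures $|\psi|^2dx$ is a weak $L^1$
limit. It is therefore absolutely continuous, and gives mass at least
$c(\omega)$ to each $\omega$ of positive measure. \qed

\section{Proof of Proposition \ref{low}}\label{lowsec}

We use the following case of Garrigue's strong unique continuation theorem.

\begin{theorem}[\cite{Gar}]\label{ucp}
Let $V\in L^2_{loc}(\R^k)$ satisfy $\|Vf\|\le C\|f\|_{H^\sigma}$ for some
$\sigma<\frac32$ and all $f\in H^2(\R^k)$. If $\Phi\in H^2_{loc}(\R^k)$ solves
$-\Delta\Phi+V\Phi=0$ and vanishes on a set of positive measure, then $\Phi=0$.
\end{theorem}

The hypothesis in \cite{Gar} is that, for some $\delta>0$ and all $R$,
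$|V|^2\one_{B_R}\le\eps_{\delta,k}(-\Delta)^{3/2-2\delta}+c_R$, with a certain
constant $\eps_{\delta,k}>0$. Ours implies it if $\sigma<\frac32-2\delta$.

As in the proofs of spectral inequalities in \cite{Kov,JL}, we select a good
ball and add a variable. Suppose that $u_j$ are unit vectors in the range of
$\one_{[1,\Lambda]}(H_V)$ with $\la u_j,\G u_j\ra\le1/j$. Since
$\|H_V^ku_j\|_{H^2}\le C\Lambda^{k}$, the functions
\[
\rho_j=\sum_{k\ge0}(2\Lambda)^{-2k}\sum_{|\alpha|\le2}|\partial^\alpha H_V^ku_j|^2
+j\int_0^T\chi\,|e^{-itH_V}u_j|^2dt
\]
are bounded in $L^1(E)$. Hence there are a constant $C_1$ and points $y_j$ such
that
\begin{equation}\label{good}
\int e^{-|x-y_j|}\rho_j(x)\,dx<C_1a_j^2,\qquad
a_j:=\|u_j\|_{L^2(B(y_j,1))} .
\end{equation}
Indeed, if the opposite inequality held at every point, integrating over the
center would give a contradiction for large $C_1$.

Put $v_{j,k}=a_j^{-1}\tau_{y_j}H_V^ku_j$. By \eqref{good},
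\begin{equation}\label{vk}
\|v_{j,k}\|_{H^2(B_R)}\le C_R(2\Lambda)^k\qquad\text{for all }R,j,k .
\end{equation}
Let $w=\sum_aW_a$ be a weight with $|V|\le w$. After passing to a subsequence,
we may assume that
\begin{itemize}
\item $v_{j,k}\to v_k$ strongly in $L^2_{loc}$ and weakly in $H^2_{loc}$, for
every $k$;
\item $\tau_{y_j}W_a\to W_a^\infty$ weakly in $L^{q_a}(E/G_a)$, for every $a$;
\item $\tau_{y_j}V\to V_\infty$ weakly in $L^2_{loc}$;
\item $y_j\to y_\infty$ modulo $\Gamma$.
\end{itemize}
The $v_k$ obey the bounds \eqref{vk}, and $\|v_0\|_{L^2(B_1)}=1$. Also
$|V_\infty|\le\sum_aW_a^\infty$, which is a weight. Passing to the limit in the
sense of distributions, we find
\begin{equation}\label{chain}
(-\Delta+V_\infty)v_k=v_{k+1}.
\end{equation}

By \eqref{vk}, the functions $a_j^{-1}\tau_{y_j}e^{-itH_V}u_j$ converge in
$L^2([0,T]\times B_R)$, for every $R$, to
\[
v(t,x)=\sum_{k\ge0}\frac{(-it)^k}{k!}v_k(x).
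\]
Moreover $\tau_{y_j}\chi\to\tau_{y_\infty}\chi$ boundedly in $L^1_{loc}$. The
last term of $\rho_j$ and \eqref{good} then show that $v=0$ almost everywhere
on $\{\tau_{y_\infty}\chi>0\}$.

For almost every $x$ we have $\sum_k(4\Lambda)^{-2k}|v_k(x)|^2<\infty$, so that
$v(\cdot,x)$ is entire. By Fubini's theorem there is a set $Y\subset E$ of
positive measure such that, for $x\in Y$, this entire function vanishes on a
set of times of positive measure. Hence $v_k=0$ on $Y$ for all $k$.

Now define
\[
\Phi(s,x)=\sum_{k\ge0}\frac{s^{2k}}{(2k)!}v_k(x).
\]
By \eqref{vk} and \eqref{chain}, $\Phi\in H^2_{loc}(\R\times E)$ and
$-\partial_s^2\Phi-\Delta\Phi+V_\infty\Phi=0$. This function vanishes on
$\R\times Y$. Estimate \eqref{sob} for $\sum_aW_a^\infty$, integrated in $s$,
verifies the hypothesis of Theorem \ref{ucp} on $\R\times E$. Thus $\Phi=0$,
and so $v_0=0$, a contradiction. \qed

\section{Proof of Proposition \ref{smooth}(b)}\label{coulomb}

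This is the estimate needed for Coulomb systems, and we prove it without
Strichartz estimates. The passage from lattice point counts to weighted
estimates is familiar from the study of toral eigenfunctions \cite{BR,BGSZ}.
Here the count must be uniform in the center and the radius of the shell. We
obtain it from a theorem of Andrews \cite{And}: a convex polytope in $\R^m$,
$m\ge2$, with integer vertices and volume $A>0$ has at most
$C_mA^{(m-1)/(m+1)}$ vertices.

We use the notation of Section \ref{red}, with $\dim F=3$.

\begin{lemma}\label{count}
A ball of radius $R\ge1$ contains at most $CMR^{3/2}$ points of $S$, where $C$
depends only on $\Gamma_1$.
\end{lemma}

\begin{proof}
Let $c_0=\min\{|k|^2:0\ne k\in\Gamma_1^*\}$. Cover $[\nu-M,\nu+M]$ by $O(M)$
half-open intervals of length $c_0$. For one such interval $I$, let $S_I$ be
the set of lattice points $k$ in the ball with $|k+\theta|^2\in I$. If
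$k\in S_I$ were a convex combination $\sum_it_ik_i$ of other points of $S_I$,
then
\[
c_0>\sum_it_i|k_i+\theta|^2-|k+\theta|^2=\sum_it_i|k_i-k|^2\ge c_0 .
\]
So every point of $S_I$ is a vertex of its convex hull. If the hull has
positive volume, Andrews' theorem in lattice coordinates gives
$\#S_I\le CR^{3/2}$. Otherwise $S_I$ lies in a plane. Some lattice coordinate
is not constant on this plane, and its level sets cover $S_I$ by $O(R)$ lines.
Each line contains at most two points of $S_I$.
\end{proof}

Choose a Schwartz function $\phi\ge\one_{B_1}$ on $F$ with compactly supported
Fourier transform. For $R\ge1$, the Fourier coefficients of
$\sum_{g\in\Gamma_1}\phi(R(y-g))$ are $O(R^{-3})$, and they vanish for
$|k|>CR$. Let $v$ be as in \eqref{W}. Schur's test and Lemma \ref{count} give
\[
\int_{\{y\in F/\Gamma_1:\ \dist(y,\Gamma_1)\le1/R\}}|v|^2
\le C\min\{1,MR^{-3/2}\}\|v\|^2 .
\]
Summing over $R=1,2,4,\dots$, we obtain
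\[
\int_{F/\Gamma_1}\dist(y,\Gamma_1)^{-s}|v|^2
\le C\sum_RR^s\min\{1,MR^{-3/2}\}\|v\|^2\le CM^{2s/3}\|v\|^2 .
\]
This is \eqref{W} with $\beta=2s/3<1$, so Lemma \ref{window} gives \eqref{S}.
Finally, the function in Proposition \ref{smooth}(b) belongs to $L^q(E/G)$ for
$2<q<3/s$, so it is a weight. \qed

\section{Appendix: Proof of Lemma \ref{examples}}

It suffices to treat one summand $f$. The quotient $\R^d/Z$ is the product of a
torus and a Euclidean space. Consider real finite sums of products of a
trigonometric polynomial on the first factor and a Schwartz function with
compactly supported Fourier transform on the second. They belong to
$\B(\R^d)$, and they are dense in the real spaces $L^q(\R^d/Z)$ and
$C_0(\R^d/Z)$.

We first find $g\ge0$ such that, for every $\eps>0$,
\begin{equation}\label{one}
|f-U|\le\eps(1+g)\qquad\text{for some }U\in\B(\R^d).
\end{equation}
Under (V1), choose $U_k$ with $\|f-U_k\|_{L^q}\le4^{-k}$, and put
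$g=\sum_k2^k|f-U_k|\in L^q(\R^d/Z)$. Under (V2), fix $s<s'<\frac32$. Let
$g=\dist(\cdot,a+Z)^{-s'}$ where this distance is less than $1$, and $g=0$
elsewhere. Cutting $f$ off within a small distance $\delta$ of $a$ changes it
by at most $C\delta^{s'-s}g$ and leaves a function in $C_0(\R^3/Z)$. This
proves \eqref{one} in both cases.

Let $\pi x=x_i$ or $\pi x=x_i-x_j$, and let $G=\pi^{-1}(Z)$, so that $m(G)=d$.
Then $U\circ\pi\in\B(E)$. By Proposition \ref{smooth}, $1+g\circ\pi$ is bounded
by a smoothing weight. Hence $f\circ\pi$ is admissible.

For the box, $U(x_i^\flat-x_j^\flat)$ is continuous and periodic, so it is a
uniform limit of real trigonometric polynomials. Let $\tilde g$ be the
$\Gamma_0$-periodic extension of the restriction of $g$ to
$\prod_k[-\ell_k,\ell_k)$. Every $y^\flat$ is congruent modulo $\Gamma_0$ to
$\iota y$, for some diagonal matrix $\iota$ with entries $\pm1$. Therefore
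\[
g(x_i^\flat-x_j^\flat)\le\sum_{\iota,\iota'}\tilde g(\iota x_i-\iota'x_j)
\qquad\text{a.e.}
\]
Under (V1), $\tilde g\in L^q(\R^d/\Gamma_0)$. Under (V2), $\tilde g$ is bounded
by a finite sum of functions $\dist(\cdot,a'+\Gamma_0)^{-s'}$. In both cases
Proposition \ref{smooth} bounds the right-hand side by a smoothing weight. By
\eqref{one}, $f(x_i^\flat-x_j^\flat)$ is admissible. The same argument applies
to $f(x_i^\flat)$. \qed

\begin{thebibliography}{99}

\bibitem{AM}
N.~Anantharaman and F.~Maci\`a, \emph{Semiclassical measures for the
Schr\"odinger equation on the torus}, J. Eur. Math. Soc. \textbf{16} (2014),
1253--1288.

\bibitem{And}
G.~E. Andrews, \emph{A lower bound for the volume of strictly convex bodies
with many boundary lattice points}, Trans. Amer. Math. Soc. \textbf{106}
(1963), 270--279.

\bibitem{BLR}
C.~Bardos, G.~Lebeau, and J.~Rauch, \emph{Sharp sufficient conditions for the
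observation, control, and stabilization of waves from the boundary}, SIAM J.
Control Optim. \textbf{30} (1992), 1024--1065.

\bibitem{Bou}
J.~Bourgain, \emph{On the control problem for Schr\"odinger operators on tori},
Geometric Aspects of Functional Analysis, Lecture Notes in Math., vol. 2116,
Springer, 2014, 97--105.

\bibitem{BBZ}
J.~Bourgain, N.~Burq, and M.~Zworski, \emph{Control for Schr\"odinger operators
on 2-tori: rough potentials}, J. Eur. Math. Soc. \textbf{15} (2013),
1597--1628.

\bibitem{BR}
J.~Bourgain and Z.~Rudnick, \emph{Restriction of toral eigenfunctions to
hypersurfaces and nodal sets}, Geom. Funct. Anal. \textbf{22} (2012), 878--937.

\bibitem{BGSZ}
N.~Burq, P.~Germain, M.~Sorella, and H.~Zhu, \emph{Trace and observability
inequalities for Laplace eigenfunctions on the torus}, arXiv:2507.16599.

\bibitem{BZhu}
N.~Burq and H.~Zhu, \emph{Observability of Schr\"odinger propagators on tori in
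rough settings}, arXiv:2509.23965.

\bibitem{BZw}
N.~Burq and M.~Zworski, \emph{Control for Schr\"odinger operators on tori},
Math. Res. Lett. \textbf{19} (2012), 309--324.

\bibitem{CGMZ}
J.~Chong, M.~Grillakis, M.~Machedon, and Z.~Zhao, \emph{Global estimates for
the Hartree--Fock--Bogoliubov equations}, Comm. Partial Differential Equations
\textbf{46} (2021), 2015--2055.

\bibitem{Gar}
L.~Garrigue, \emph{Unique continuation for many-body Schr\"odinger operators
and the Hohenberg--Kohn theorem}, Math. Phys. Anal. Geom. \textbf{21} (2018),
27; corrected version, arXiv:1804.07564.

\bibitem{GK}
W.~Green and P.~Kleinhenz, \emph{Observability of Schr\"odinger equations in
Euclidean space}, arXiv:2604.11695.

\bibitem{Har}
A.~Haraux, \emph{S\'eries lacunaires et contr\^ole semi-interne des vibrations
d'une plaque rectangulaire}, J. Math. Pures Appl. \textbf{68} (1989), 457--465.

\bibitem{Hong}
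Y.~Hong, \emph{Strichartz estimates for $N$-body Schr\"odinger operators with
small potential interactions}, Discrete Contin. Dyn. Syst. \textbf{37} (2017),
5355--5365.

\bibitem{IO}
R.~J. Iorio and M.~O'Carroll, \emph{Asymptotic completeness for multi-particle
Schroedinger Hamiltonians with weak potentials}, Comm. Math. Phys. \textbf{27}
(1972), 137--145.

\bibitem{Jaf}
S.~Jaffard, \emph{Contr\^ole interne exact des vibrations d'une plaque
rectangulaire}, Portugal. Math. \textbf{47} (1990), 423--429.

\bibitem{Jak}
D.~Jakobson, \emph{Quantum limits on flat tori}, Ann. of Math. \textbf{145}
(1997), 235--266.

\bibitem{JL}
D.~Jerison and G.~Lebeau, \emph{Nodal sets of sums of eigenfunctions}, Harmonic
Analysis and Partial Differential Equations, Univ. Chicago Press, 1999,
223--239.

\bibitem{Kato}
T.~Kato, \emph{Wave operators and similarity for some non-selfadjoint
operators}, Math. Ann. \textbf{162} (1966), 258--279.

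\bibitem{Kom}
V.~Komornik, \emph{On the exact internal controllability of a Petrowsky
system}, J. Math. Pures Appl. \textbf{71} (1992), 331--342.

\bibitem{Kov}
O.~Kovrijkine, \emph{Some results related to the Logvinenko--Sereda theorem},
Proc. Amer. Math. Soc. \textbf{129} (2001), 3037--3047.

\bibitem{LM}
K.~Le Balc'h and J.~Martin, \emph{Observability estimates for the Schr\"odinger
equation in the plane with periodic bounded potentials from measurable sets},
arXiv:2304.08050.

\bibitem{LY}
K.~Le Balc'h and J.~Yu, \emph{Quantitative observability of the Schr\"odinger
equation in the torus from open sets}, arXiv:2605.02480.

\bibitem{LS}
M.~Lindner and M.~Seidel, \emph{An affirmative answer to a core issue on limit
operators}, J. Funct. Anal. \textbf{267} (2014), 901--917.

\bibitem{Dec}
\emph{Lossless subcritical decoupling for positively curved hypersurfaces},
preprint, arXiv:2612.48329.

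\bibitem{Tau}
M.~T\"aufer, \emph{Controllability of the Schr\"odinger equation on unbounded
domains without geometric control condition}, ESAIM Control Optim. Calc. Var.
\textbf{29} (2023).

\bibitem{Wei}
L.~Wei, \emph{Sharp endpoint Strichartz estimates on the torus from a single
subcritical estimate}, arXiv:2612.43362.

\bibitem{WZZ}
J.~Wu, T.~Zhang, and R.~Zhou, \emph{Robust observability for Schr\"odinger
equations with singular potentials on 2D compact hyperbolic surfaces},
arXiv:2610.34287.

\bibitem{Wun}
J.~Wunsch, \emph{Periodic damping gives polynomial energy decay}, Math. Res.
Lett. \textbf{24} (2017), 571--580.

\end{thebibliography}
\end{document}
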